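\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{Thm}{Theorem}
\newtheorem{Lem}{Lemma}
\theoremstyle{remark}
\newtheorem{Rem}{Remark}[section]
\theoremstyle{definition}
\newtheorem{Ass}{Assumption}
\newtheorem*{Conv}{Convention}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\de}{\partial}
\newcommand{\frg}{\mathfrak{g}}
\newcommand{\sfa}{\mathsf{a}}
\newcommand{\sfB}{\mathsf{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\tD}{\widetilde{\mathcal{D}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cyc}{\mathrm{cyc}}
\newcommand{\OO}{\boldsymbol{\Omega}}
\DeclareMathOperator{\Imb}{Imb}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}

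\begin{document}
\title[Completeness of loop observables]{Loop observables for $BF$ theories yield all the real cohomology of knots in dimension four and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\ge4$, each real cohomology class of the space of framed or unframed imbeddings of a circle into $\R^n$ is the expectation value of a Batalin--Vilkovisky loop observable of $BF$ theory. The main step is a proof of the conjecture that the configuration space integrals of Cattaneo, Cotta-Ramusino and Longoni define a quasi-isomorphism. The result on integrals is extended to knots in any closed simply connected manifold of dimension at least four.
\end{abstract}
\maketitle

\section{Introduction}
Generalized Wilson loops for $BF$ theories in any dimension were introduced by Cattaneo, Cotta-Ramusino and Rossi \cite{CCR}, with full proofs in \cite{CR}. They are observables in the Batalin--Vilkovisky (BV) sense. Up to anomalies, their expectation values are cohomology classes of the space of framed imbeddings of a circle.

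It was left open which classes arise. In even dimensions the construction of \cite{CCR} keeps only the odd part of the Wilson loop, and its authors point out a nontrivial class that it misses.

In this paper we show that in $\R^n$, $n\ge4$, \emph{every} real cohomology class is the expectation value of a loop observable (Theorem~\ref{thm-obs}). The parity of $n$ plays no role. The observables that do not refer to a parametrization account for the whole cohomology of unparametrized knots, except for the powers of the Euler class (Theorem~\ref{thm-cyc}). Each of them is a Taylor coefficient of a generalized Wilson loop (Theorem~\ref{thm-wilson}).

The Feynman integrals of the theory are configuration space integrals \cite{BT,K1}. Cattaneo, Cotta-Ramusino and Longoni \cite{CCL} proved that they define a chain map on a complex of graphs, and that nonzero trivalent cocycles give nonzero classes. Some further classes were shown to be nonzero in \cite{Lo,Sa}. For long knots, the collapse theorem of Lambrechts, Turchin and Voli\'c \cite{LTV} implies that graph cohomology is abstractly isomorphic to the cohomology of knots. That the \emph{integrals} yield all classes is a conjecture going back to \cite{CCL}. It is recorded as open in \cite{Koy} and in \cite{KKV}, where the analogue for braids is proved.

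We prove this conjecture for knots and links, closed or long, framed or not (Theorem~\ref{thm-qi}). We also prove a version for knots in an arbitrary closed simply connected manifold (Theorem~\ref{thm-M}).

The idea is to allow graphs with some vertices pinned at marked points of the knot. Integration then commutes strictly with cutting arcs out of the knot, and both sides can be recovered from the pieces.

Several ingredients are borrowed. Cut knots come from embedding calculus \cite{GW,We,Si}, which was related to the trivalent integrals by Voli\'c \cite{Vo}. The graph models for configuration spaces are due to Kontsevich \cite{K3,LV} and to Campos and Willwacher \cite{CW}; we reprove the versions we need. The passage from graphs to observables adapts arguments of Kontsevich \cite{K2} and of Loday and Quillen \cite{LQ}.

\section{$BF$ theories and loop observables}
\subsection{Spaces of imbeddings}
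\begin{Ass}
We assume that $n\ge4$ and that $F\to S^{n-1}$ is a smooth bundle with compact simply connected fiber.
\end{Ass}

Let $X$ be a finite disjoint union of oriented circles, compact intervals, closed half-lines and lines. We denote by $\Imb_F(X)$ the space of smooth imbeddings $\gamma\colon X\to\R^n$ together with a lift of the unit tangent vector to $F$. If $X$ is not compact, both are prescribed outside a fixed compact set: the ends are mapped affinely to rays with distinct directions, and the lift is constant on each end. All boundary points and marked points lie in the interior of this compact set.

The choice $F=S^{n-1}$ gives unframed knots. The Stiefel manifold $F=V_2(\R^n)$ gives knots with a companion, as in \cite{CCR}, and $F=\mathrm{Spin}(n)$ gives full framings with a spin lift. Forms on these spaces are compatible systems of forms on finite-dimensional smooth families. They compute real singular cohomology, since the spaces are smoothly paracompact \cite{KM}.

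Let $\theta\in\Omega^{n-1}(F)$ be the pullback of the round unit volume form, so that $\theta^2=0$. We fix a quasi-isomorphic dg subalgebra $\Lambda\subset\Omega^*(F)$ containing $\theta$, with $\Lambda^0=\R$ and $\Lambda^1=0$. For example, take the constants, a complement of the exact $2$-forms, and all forms of higher degree. For $F=S^{n-1}$ we take $\Lambda=\R\oplus\R\theta$.

\subsection{Loop functionals}
\begin{Conv}
All symbols and operators obey the Koszul sign rule for the total degree, i.e., ghost number plus form degree.
\end{Conv}

Let $\frg$ be a Lie algebra of dimension $N$. The BV fields of $BF$ theory on $\R^n$ form two superfields \cite{CCR,CR}: a $\frg$-valued $\sfa$ of degree $1$ and a $\frg^*$-valued $\sfB$ of degree $n-2$. Let $P$ be the free graded commutative algebra on their components $x^1,\dots,x^N$ and $y_1,\dots,y_N$. Let $P_{\ge3}$ be the span of the monomials with at least three factors.

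Fix a finite set $X_0\subset X$ of \emph{marked points} that contains $\de X$ and meets every circle. The components of $X\setminus X_0$ are called \emph{arcs}. We use three kinds of vertices:
\begin{itemize}
\item the marked points;
\item \emph{moving} vertices, each assigned to an arc, and linearly ordered on each arc;
\item \emph{bulk} vertices.
\end{itemize}
Those of the first two kinds are \emph{knot vertices}. A moving (resp.\ bulk) vertex $v$ comes with a symbol $[v]$ of degree $-1$ (resp.\ $-n$), which stands for integration over its position. A \emph{loop functional} is a finite linear combination of expressions
\begin{equation}\label{fun}
\prod_{v\notin X_0}[v]\ \prod_v f_v(v)\prod_{v\text{ knot}}\lambda_v(v),\qquad f_v\in P,\ \lambda_v\in\Lambda .
\end{equation}
Here $f_v(v)$ is a polynomial in the superfields at $v$, and the \emph{decoration} $\lambda_v(v)$ is pulled back by the framing. We require $f_v\in P_{\ge3}$ at bulk vertices and $\deg f_v\lambda_v>0$ at moving vertices.

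We treat \eqref{fun} as a formal multilinear expression, independent of the names of the moving and bulk vertices. The resulting space is denoted by $\cO(X)$. Thus \eqref{fun} is a product of interaction terms and Chen integrals. The observables of \cite{CCR} are series of such terms.

For $X=S^1$ there is a variant $\cO^\cyc$, with no marked point and with a nonempty cyclically ordered set of moving vertices. Everything up to the end of Section~\ref{sec-exp} applies to it verbatim.

\subsection{The BV operator}
For $u\ne v$, let $\Pi_{uv}$ be the operator of degree $1-n$ that is a derivation in $f_u$ and in $f_v$, with
\[
\Pi_{uv}\,x^i(u)y_j(v)=\Pi_{uv}\,y_j(u)x^i(v)=\delta^i_j
\]
and zero on other pairs of generators. Let $\mu_{uv}$ identify $u$ with $v$ and multiply their labels. The new vertex is marked if one of the two was, and a knot vertex if one of the two was. For any two operators $\Pi,\Pi'$ of this kind and distinct $u,v,w$ we have
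\begin{equation}\label{rel}
\Pi_{vu}=(-1)^n\Pi_{uv},\quad \Pi\Pi'=(-1)^{n-1}\Pi'\Pi,\quad
\Pi_{vw}\mu_{uv}=\mu_{uv}(\Pi_{uw}+\Pi_{vw}).
\end{equation}

Put $\iota_v=\de/\de[v]$. Write $u\prec v$ if $u$ and $v$ are consecutive knot vertices, at least one of which is moving. In this case set $\epsilon_{uv}=\iota_u$ if $u$ is moving and $\epsilon_{uv}=-\iota_v$ otherwise. We define
\begin{equation}\label{BV}
\OO:=\dd_\Lambda+\sum_{\{w,v\},\ w\text{ bulk}}\iota_w\,\mu_{wv}\Pi_{wv}
+\sum_{u\prec v}\epsilon_{uv}\,\mu_{uv}\bigl(1+\theta(v)\Pi_{uv}\bigr).
\end{equation}
If $w$ and $v$ are both bulk vertices, the summand does not depend on their order, by \eqref{rel}. An \emph{observable} is a loop functional with $\OO O=0$.

\begin{Rem}
The operator $\OO$ is the de~Rham differential on imbeddings plus the quantum BV operator of the free action, with $\hslash$ absorbed in $\sfB$. The terms $\epsilon_{uv}\mu_{uv}$ are the boundary terms of the iterated integrals. The terms containing $\Pi$ come from the BV Laplacian, which contracts two fields at the same point. So $\OO O=0$ is the closedness condition of \cite{CCR}, with one difference: there the contraction of two fields on the knot is discarded by point splitting, whereas we keep it as the $\theta$-term. We take \eqref{BV} as the definition of the regularized operator. Theorem~\ref{thm-chain} shows that no anomaly is left.
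\end{Rem}

\begin{Lem}\label{lem-sq}
$\OO^2=0$.
\end{Lem}
\begin{proof}
The operator $\dd_\Lambda$ anticommutes with the other terms, and so do two terms involving disjoint pairs of vertices. It remains to consider the identifications $\mu$ of three vertices.

For knot vertices $u\prec v\prec w$, the two orders of merging both give $\mu(1+\theta(\Pi_{uv}+\Pi_{uw}+\Pi_{vw}))$, with opposite signs. For $u\prec v$ and a bulk vertex $w$, the terms add up to a multiple of
\[
\mu\,\theta\,(\Pi_{wv}\Pi_{wu}+\Pi_{uw}\Pi_{wv})=0 .
\]
For bulk vertices $w,w'$ and any $v$, put $a=\Pi_{wv}$, $b=\Pi_{w'v}$, $c=\Pi_{ww'}$. The terms add up to $\iota_{w'}\iota_w\mu$ times
\[
(a+b)c+(b+(-1)^nc)a+(-1)^n(a+c)b=0 .
\]
In each case only \eqref{rel} and $\theta^2=0$ are used.
\end{proof}

\begin{Rem}\label{rem-nonab}
We move every interaction into the observable, as \cite{CCR} does with the cosmological term. Let $S_1=[w]\,\frac12f_{ij}^k(y_kx^ix^j)(w)$ be the cubic term of the $BF$ action, and let $g$ be a formal coupling constant. The BV operator of the nonabelian theory is $e^{-gS_1}\OO e^{gS_1}$, and its expectation values are the free ones of $e^{gS_1}O$. Hence an observable $O$ in our sense gives an observable $e^{-gS_1}O$ of the nonabelian theory, with the same expectation value.
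\end{Rem}

\section{Expectation values}\label{sec-exp}
\subsection{Feynman diagrams}
A \emph{diagram} is an expression \eqref{fun} in which $\prod f_v(v)$ is replaced by a monomial in \emph{edges} $\omega_{uv}=(-1)^n\omega_{vu}$ of degree $n-1$. Loops $\omega_{vv}$ and multiple edges are allowed. A knot vertex is \emph{bare} if it has no edge and its decoration is constant. We require the following:
\begin{itemize}
\item bulk vertices have valence at least three;
\item no moving vertex is bare;
\item there is no \emph{vacuum component}, i.e., no component of the graph of edges without knot vertices.
\end{itemize}

Diagrams span a space $\tD(X)$. Set $\Pi_{uv}=\de/\de\omega_{uv}$, and let $\mu_{uv}$ identify two vertices. Then \eqref{rel} holds, so \eqref{BV} defines a differential $\de$ on $\tD(X)$.

Diagrams with a loop or a multiple edge span a subcomplex, and we call the quotient $\cD(X)$. For $F=S^{n-1}$, the variant $\cD^\cyc$ is the complex of \cite{CCL} up to sign conventions, with $\theta$ as their small loop on a knot vertex. For a union of lines without marked points, $\cD(X)$ is the corresponding complex for long links \cite{KMV}.

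Wick's theorem is expressed by the map
\[
W\colon\cO(X)\to\cD(X),\qquad
W(O):=\exp\Bigl(\sum_{\{u,v\},\,u\ne v}\omega_{uv}\Pi_{uv}\Bigr)O\,\Big|_{x=y=0},
\]
in which terms with multiple edges or vacuum components are dropped.

\subsection{Configuration space integrals}
Given $\Gamma\in\cD(X)$, place each knot vertex at the point $\gamma(t_v)$ and each bulk vertex anywhere in $\R^n$. Read $\omega_{uv}$ as the pullback of the unit volume form of $S^{n-1}$ by the direction from $u$ to $v$. Integrating over the positions of the moving and bulk vertices gives a form $I(\Gamma)$ on $\Imb_F(X)$.

The integral converges because the integrand extends smoothly to the compactified configuration space, a bundle of manifolds with corners (\cite[Appendix]{BT}; see \cite{KMV} for noncompact $X$). We also write $I$ for the composite map on $\tD(X)$. The \emph{expectation value} of $O$ is
\[
\langle O\rangle:=I(W(O)).
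\]

The orientation conventions for the two kinds of symbols $[v]$ are chosen so that the boundary terms in Stokes' formula have the signs in \eqref{BV}. This is possible because reversing either convention changes the sign of exactly one of the two sums.

The next result is essentially that of \cite{CCL}. We include the proof, since we have added marked points and decorations.

\begin{Thm}\label{thm-chain}
$W$ and $I$ are chain maps. In particular $\dd\langle O\rangle=\langle\OO O\rangle$.
\end{Thm}
\begin{proof}
Before any term is dropped, and modulo loops, $W$ commutes with $\iota_v$, $\Pi_{uv}$ and $\mu_{uv}$. For $\mu_{uv}$ this is the last relation in \eqref{rel}. The dropped terms span a subcomplex, so $W$ is a chain map.

By Stokes' theorem, $\dd I(\Gamma)$ is $I(\dd_\Lambda\Gamma)$ plus a sum over the faces of codimension one.

Consider first the face where a set $T$ collapses to a point. It consists of $q$ bulk vertices and $p$ consecutive knot vertices, at most one of them marked. The face fibers over the configuration space for $\Gamma/T$. Its fiber $B_T$ consists of the configurations of $T$ in $\R^n$ whose knot vertices lie in order on a line parallel to the tangent, modulo translations and dilations. Only the $e$ edges inside $T$ vary along $B_T$. Their integral $a_T$ over $B_T$ is a form on a point if $p=0$, and is pulled back from $S^{n-1}$ if $p>0$.

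Let $|T|=2$. If $q>0$, then $B_T$ is a sphere, and $a_T$ is $\pm1$ or $0$ according as $e=1$ or $e=0$. If $q=0$, then $a_T=\theta^e$. These faces give the two sums in \eqref{BV}.

Let $|T|\ge3$. We claim that $a_T=0$. If a knot vertex has no edge in $T$, or a bulk vertex has at most one, that vertex can be moved in $B_T$ without changing the direction of any edge. Then the integrand is degenerate.

If a bulk vertex $w$ has exactly two neighbors $u,v$ in $T$, we use Kontsevich's involution \cite{K1}, which reflects $w$ in the midpoint of $u$ and $v$. It multiplies the orientation by $(-1)^n$ and the integrand by $(-1)^{n-1}$, so $a_T=0$.

Otherwise $2e\ge3q+p$. For $p=0$ the degree of $a_T$ is $(n-1)e-(nq-n-1)>0$. For $p>0$ we have $2(e-q)\ge p+q\ge3$, so the degree is
\[
(n-1)e-(nq+p-2)=(n-3)(e-q)+(2e-3q-p)+2\ge2n-4>n-1 .
\]
This proves the claim.

Finally, let $q$ bulk vertices and $p$ moving vertices escape to infinity. If one of them has a decoration of positive degree, the integrand vanishes on the face, since the framing is constant there. Otherwise at least $(3q+p)/2$ edges touch them. On the face these edges are pulled back from a manifold of dimension $nq+p-1$. This is less than their total degree, so the face contributes nothing.
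\end{proof}

\section{Completeness of the configuration space integrals}
\begin{Thm}\label{thm-qi}
For every $n\ge4$ and all $X$, $X_0$ and $F$, the map $I$ induces isomorphisms
\[
H^*(\tD(X))\cong H^*(\cD(X))\cong H^*(\Imb_F(X);\R).
\]
\end{Thm}

The proof is the same for $\tD$ and $\cD$, so we write $\cD$ for either. We repeatedly use the following \emph{cone argument}. Suppose that $Q=Q_1\oplus Q_2$ is a complex, that $Q_2$ is a subcomplex, and that the component $Q_1\to Q_2$ of the differential is bijective. Then $Q$ is acyclic.

\subsection{Marked points and intervals}
The differential never turns a nonbare vertex into a bare one. It makes a bare marked point nonbare only by merging it with an adjacent moving vertex.

\begin{Lem}\label{lem-mark}
\textup{(a)} Let $z\in X\setminus X_0$. Let $\sigma$ insert $z$ as a bare marked point, summing over its positions among the moving vertices of its arc. Then $\sigma$ is a quasi-isomorphism and $I\sigma=I$.

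\textup{(b)} Suppose that $X$ contains no circle and no line, and let $S$ consist of one marked point from each compact component. Let $\cA(S)\subset\cD(X)$ be spanned by the diagrams without moving vertices in which all marked points outside $S$ are bare. Then this inclusion is a quasi-isomorphism.
\end{Lem}
\begin{proof}
(a) Let $\Gamma$ have $p$ moving vertices on the arc of $z$. We may insert a bare $z$ in one of $p+1$ gaps, or turn one of the $p$ vertices into $z$. Every diagram for $X_0\cup\{z\}$ arises in one of these ways from a unique $\Gamma$.

The part $\phi$ of $\de$ that merges a bare $z$ with a neighbor is the coboundary $\R^{p+1}\to\R^p$ of a subdivided interval. It is onto, and its kernel is spanned by $\sigma\Gamma$. The other terms of $\de\sigma\Gamma$ are exactly those of $\sigma\de\Gamma$. So $\sigma$ is an injective chain map. The cone argument applies to its cokernel, split according as $z$ is bare or not. The identity $I\sigma=I$ just subdivides the domain of integration.

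(b) Let $z\notin S$ be a boundary point and $J$ the adjacent arc. Consider the subcomplex in which $z$ is bare and $J$ has no moving vertex. In the quotient, let $Q_1$ be the part where $z$ is bare and $Q_2$ the rest. Merging $z$ with the nearest vertex on $J$ is a bijection $Q_1\to Q_2$. So $z$ and $J$ may be deleted. Repeating this leaves $\cA(S)$.
\end{proof}

\begin{Lem}\label{lem-int}
Theorem~\ref{thm-qi} holds if $X$ contains no circle and no line.
\end{Lem}
\begin{proof}
Shrinking the components shows that evaluation at $S$ is a homotopy equivalence $\Imb_F(X)\to\Conf_S(\R^n)\times F^S$. Write $\cA(S)=\cG(S)\otimes\Lambda^{\otimes S}$, where $\cG(S)$ consists of the undecorated diagrams. We compute $H^*(\cG(S))$ following \cite{K3,LV}.

Fix $z\in S$. The diagrams in which $z$ has no edge, or a single edge leading to another point of $S$, form the subcomplex
\[
\cG(S\setminus z)\otimes\Bigl(\R\oplus\bigoplus_{v\in S\setminus z}\R\,\omega_{zv}\Bigr).
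\]
In the quotient, let $Q_1$ be the part where $z$ has a single edge, leading to a bulk vertex. Let $Q_2$ be the part where $z$ has valence at least two. Contracting the edge at $z$ is a bijection $Q_1\to Q_2$. Its inverse turns $z$ into a bulk vertex and attaches a new $z$ to it. So the quotient is acyclic.

Order $S$. By induction, $H^*(\cG(S))$ has a basis consisting of the products $\prod_{z\in S}b_z$, where $b_z$ is $1$ or $\omega_{zv}$ with $v<z$. By the Leray--Hirsch theorem, the same products form a basis of $H^*(\Conf_S(\R^n))$. Since $H^*(\Lambda)=H^*(F)$, the claim follows from Lemma~\ref{lem-mark}(b).
\end{proof}

\subsection{Cutting the knot}
An $r$-cube of spaces $T\mapsto E_T$, $T\subset\{1,\dots,r\}$, is \emph{$k$-cartesian} if the map from $E_\emptyset$ to the homotopy limit of the other spaces is $k$-connected. It is \emph{$k$-cocartesian} if the map to the final space from the homotopy colimit of the others is $k$-connected. We use two published results.

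\begin{itemize}
\item[(GK)] \cite[Theorems B and C]{GK}. Remove $r\ge2$ disjoint handles of index $q$ from a compact manifold in all possible ways. The resulting cube of spaces of imbeddings into an $n$-manifold, $n\ge4$, is $(3-n+r(n-q-2))$-cartesian. Part of the boundary may be kept fixed in the boundary of the target.
\item[(G)] \cite[Theorem 2.6]{Go}. Suppose that each $t$-dimensional face of an $r$-cube, $t\ge1$, is $k(t)$-cartesian, with $k$ nondecreasing. Then the cube is $k'$-cocartesian, where $k'$ is the minimum of $r-1+\sum k(t_\alpha)$ over the partitions $r=\sum t_\alpha$.
\end{itemize}

For a cube of cochain complexes with maps $C_{T'}\to C_T$, $T\subset T'$, we denote by $\Tot C$ the iterated mapping cone. In it $C_T$ is shifted down by $|T|$.

\begin{Lem}\label{lem-cube}
\textup{(a)} Let $c>0$. If each $t$-dimensional face of an $r$-cube $E$, $t\ge1$, is $\lceil ct\rceil$-cartesian, then the cube of real cochains satisfies $H^j(\Tot C^*(E))=0$ for $j<cr$.

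\textup{(b)} Let $J_1,\dots,J_r$ be arcs with disjoint compact closures, and put $X_T=X\setminus\bigcup_{i\in T}J_i$. Then \textup{(a)} applies with $c=1/2$ to $E_T=\Imb_F(X_T)$.
\end{Lem}
\begin{proof}
(a) By (G), the total cofiber of $E$ has no reduced homology in degrees up to $r-1+\lceil cr\rceil$. The complex $\Tot C^*(E)$ computes its reduced cohomology, shifted down by $r$.

(b) The restriction that forgets one arc is a fibration. By general position, the ways of filling in the arc form a nonempty connected space, because $n\ge4$ and the target is simply connected. The ways of filling in the framing do so too, because the fiber of $F$ is simply connected. So the edges of the cube are $1$-connected.

For $t\ge2$ and unframed imbeddings, (GK) shows that the $t$-dimensional faces are $(t-1)(n-3)$-cartesian, and $(t-1)(n-3)\ge\lceil t/2\rceil$. (If $X$ is not compact, first delete tubular neighborhoods of the prescribed rays.) Framings do not affect this estimate, since the spaces of sections of a bundle over the $X_T$ form a cartesian cube.
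\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-qi}]
We use induction on the number of circles and lines in $X$, starting from Lemma~\ref{lem-int}. By Lemma~\ref{lem-mark}(a), the cohomology of the cone of $I$ does not depend on $X_0$. Given any $r$, we may therefore assume that one circle or line contains arcs $J_1,\dots,J_r$ as in Lemma~\ref{lem-cube}(b).

The complex $\cD(X_T)$ is the subcomplex of $\cD(X)$ spanned by the diagrams with no moving vertex on $J_i$ for $i\in T$. The integral of such a diagram depends only on the restriction of the framed imbedding to $X_T$. So $I$ is a map of cubes
\[
\cD(X_T)\longrightarrow\Omega^*(\Imb_F(X_T)).
\]
By induction it is a quasi-isomorphism for $T\ne\emptyset$. Hence the cone of $I$ for $X$ is quasi-isomorphic to the cone of
\begin{equation}\label{tot}
\Tot\cD(X_\bullet)\longrightarrow\Tot\Omega^*(\Imb_F(X_\bullet)).
\end{equation}
By Lemma~\ref{lem-cube}, the target has no cohomology in degrees below $r/2$.

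The source is quasi-isomorphic to $\cD(X)/\sum_i\cD(X_{\{i\}})$, which is spanned by the diagrams having a moving vertex on every $J_i$. Let such a diagram have $e$ edges, $q$ bulk vertices and $p\ge r$ moving vertices, $p'$ of which carry an edge. Then $2e\ge3q+p'$, and the other moving vertices have decorations of degree at least two. So the degree of the diagram is at least
\begin{equation}\label{deg}
(n-1)e-nq-p'+(p-p')\ \ge\ \frac{n-3}2(q+p')+(p-p')\ \ge\ \frac r2 .
\end{equation}
Thus the cone of $I$ has no cohomology in degrees below $r/2-1$. As $r$ is arbitrary, it is acyclic.
\end{proof}

\begin{Rem}
The bound $n\ge4$ is sharp. For unframed knots in $\R^3$ the space $H^0$ has uncountable dimension, while there are only countably many diagrams.
\end{Rem}

\subsection{Unparametrized knots}
The forms $I(\Gamma)$, $\Gamma\in\cD^\cyc$, descend to the space $\mathcal U_F=\Imb_F(S^1)/\Diff^+(S^1)$. Let $\chi\in H^2(\mathcal U_F)$ be the Euler class of the universal circle bundle. The following theorem, an analogue of Jones' theorem for loop spaces \cite{J}, determines the cohomology of the original complex of \cite{CCL}.

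\begin{Thm}\label{thm-cyc}
The map $I$ and the powers of $\chi$ give an isomorphism
\[
H^*(\cD^\cyc)\oplus\R[\chi]\ \cong\ H^*(\mathcal U_F;\R).
\]
The same holds for $\tD^\cyc$.
\end{Thm}
\begin{proof}
Mark one point $z\in S^1$ and write $\cD(S^1)=\R\oplus\cD^+$, where $\R$ is spanned by the empty diagram. Let $\sigma\colon\cD^\cyc\to\cD^+$ insert a bare $z$, summing over all gaps. Let $\beta\colon\cD^+\to\cD^\cyc[-1]$ vanish if $z$ is bare, and otherwise turn $z$ into a moving vertex by multiplying by $[z]$.

We argue as in Lemma~\ref{lem-mark}(a). The map $\phi$ is now the coboundary of a subdivided circle, with kernel $\operatorname{im}\sigma$ and with cokernel detected by $\beta$. This remains true after dividing by the finite symmetry group of a diagram. So $\beta$ is a surjective chain map, and $\sigma\colon\cD^\cyc\to\ker\beta$ is a quasi-isomorphism.

Since $\Diff^+(S^1)$ retracts onto the rotations, $H^*(\mathcal U_F)$ is computed by the complex $\Omega_{\mathrm{bas}}$ of forms on $\Imb_F(S^1)$ that are basic for rotations. Contraction $\iota_\xi$ with the generator of rotations gives the Gysin sequence
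\[
0\to\Omega_{\mathrm{bas}}\to\Omega_{\mathrm{inv}}\to\Omega_{\mathrm{bas}}[-1]\to0 .
\]
The form $\psi=\int\langle\delta\gamma,\dot\gamma\rangle/\int|\dot\gamma|^2$ is a connection, and $\dd\psi$ represents a nonzero multiple of $\chi$.

Let $\bar I$ be the average of $I$ over rotations. Then $\bar I\sigma=I$. Moreover $\iota_\xi\bar I=I\beta$ up to a fixed nonzero factor, because both sides integrate over the position of $z$. Hence the exact sequence
\[
0\to\ker\beta\oplus\R[\dd\psi]\to\cD^+\oplus\R[\psi,\dd\psi]\to(\cD^\cyc\oplus\R[\dd\psi])[-1]\to0
\]
maps to the Gysin sequence. The middle map is a quasi-isomorphism by Theorem~\ref{thm-qi}.

The cone $C$ of $\cD^\cyc\oplus\R[\dd\psi]\to\Omega_{\mathrm{bas}}$ therefore satisfies $H^{j-2}(C)\cong H^j(C)$ for all $j$. It is bounded below, so it is acyclic.
\end{proof}

\section{Generalized Wilson loops in any dimension}
\subsection{Every class is an expectation value}
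\begin{Thm}\label{thm-obs}
Let $n\ge4$ and $\dim\frg\ge3d/(n-3)$. Then every class in $H^d(\Imb_F(X);\R)$ is represented by the expectation value of an observable $O\in\cO(X)$. Every class in $H^d(\mathcal U_F;\R)$ is represented, up to a multiple of a power of $\chi$, by the expectation value of an observable in $\cO^\cyc$.

In both cases $\langle O\rangle$ is exact if and only if $W(O)$ is a coboundary.
\end{Thm}
\begin{proof}
Let $\tD_{\le N}$ be the subcomplex spanned by the diagrams with at most $N$ edges. With the notation of \eqref{deg}, any diagram satisfies $nq+p'\le\frac n3(3q+p')\le\frac{2n}3e$. So its degree is at least $(n-3)e/3$, and $\tD_{\le N}$ contains all diagrams of degree $d$.

We define $s\colon\tD_{\le N}\to\cO$. Color the edges of a diagram with \emph{distinct} elements of $\{1,\dots,N\}$. Replace each edge $\omega_{uv}$ of color $i$ by
\[
c_i(u,v)=\tfrac12\bigl(x^i(u)\,y_i(v)+y_i(u)\,x^i(v)\bigr),
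\]
and average over all such colorings. This is well defined, as $c_i(u,v)$ has degree $n-1$ and $c_i(v,u)=(-1)^nc_i(u,v)$.

Clearly $s$ commutes with $\dd_\Lambda$, $\iota_v$ and $\mu_{uv}$. Since no color is repeated, $\Pi_{uv}$ acts on a colored diagram by deleting one factor $c_i(u,v)$, exactly as $\de/\de\omega_{uv}$ does. A uniformly distributed coloring induces a uniformly distributed coloring of the remaining edges. Hence $s$ commutes with $\Pi_{uv}$ as well, and $\OO s=s\de$.

For the same reason, the only complete Wick contraction of a colored diagram is the diagram itself, and there is none if it has a loop. So $Ws$ is the projection onto $\cD$, and $\langle s\Gamma\rangle=I(\Gamma)$. All claims now follow from Theorems~\ref{thm-qi} and~\ref{thm-cyc}.
\end{proof}

For abelian $\frg$ these observables are polynomial. For any other $\frg$, Remark~\ref{rem-nonab} turns them into formal power series in $g$.

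\subsection{Holonomies}
Write $\int f=[w]f(w)$ and $(f_1|\cdots|f_p)=[1]f_1(1)\cdots[p]f_p(p)$, where the vertices $1,\dots,p$ are in cyclic order.

Let $Q$ be the part of $P\otimes\Lambda$ of positive degree, with the product $\star$ defined by $\mu_{uv}(1+\theta\Pi_{uv})$. By the proof of Lemma~\ref{lem-sq}, this product is associative. Moreover, the Poisson bracket defined by $\mu_{uv}\Pi_{uv}$ makes $P_{\ge3}$ act on $Q$ by derivations. So for every $K$ there is a dg Lie algebra
\[
\mathfrak L=P_{\ge3}[n-1]\ltimes\mathfrak{gl}_K(Q).
\]

Let $R=\R\oplus R^+$ be a finite-dimensional graded commutative dg algebra of coupling constants, with $R^+$ a nilpotent dg ideal. Let $(h,\alpha)\in R^+\otimes\mathfrak L$ be a Maurer--Cartan element. With the signs dictated by \eqref{BV}, this means
\[
\dd h+\tfrac12\{h,h\}=0,\qquad \dd\alpha+\{h,\alpha\}+\alpha\star\alpha=0 .
\]
These equations play the role of the conditions on the couplings in \cite[Theorem 4]{CCR}. The \emph{generalized Wilson loop} is
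\[
\cH:=\exp\Bigl(\int h\Bigr)\sum_{p\ge1}\frac1p\Tr(\underbrace{\alpha|\cdots|\alpha}_{p})\ \in R\otimes\cO^\cyc .
\]
The sum is the trace of the holonomy of $\alpha$, less its constant term.

\begin{Thm}\label{thm-wilson}
In any dimension, $(\dd_R+\OO)\cH=0$. Conversely, every observable in $\cO^\cyc$ equals $\ell(\cH)$ for some generalized Wilson loop $\cH$ and some linear form $\ell$ on $R$ with $\ell\circ\dd_R=0$.
\end{Thm}
\begin{proof}
Let $C$ be the Chevalley--Eilenberg chain coalgebra of $\mathfrak L$. It is spanned by products of bulk factors $\int f$ and of unordered matrix-valued factors $[v]\alpha_v(v)$. Its differential is \eqref{BV}, with the last sum running over all ordered pairs of moving vertices.

Define $\tr\colon C\to\cO^\cyc$ by summing over the cyclic orders of the moving vertices and taking the trace of the matrix product. Terms without moving vertices are sent to zero. The cyclic orders in which $v$ follows $u$ correspond to the cyclic orders after merging $u$ and $v$. So $\tr$ is a chain map.

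Put $m=\int h+[v]\alpha(v)$. The Maurer--Cartan equation says that $e^m$ is closed, and $\cH=\tr(e^m)$. This proves the first claim.

Now let $O$ be an observable whose terms have at most $K$ moving vertices. In each term, label the gaps between consecutive vertices with distinct elements of $\{1,\dots,K\}$. Attach the elementary matrix $E_{ab}$ to the vertex between the gaps $a$ and $b$, and average over labelings. Only consecutive matrices have a nonzero product, and merging two vertices deletes one label. So this is a chain map into $C$, and it is a right inverse of $\tr$. Thus $O=\tr(c)$ for a closed $c\in C$.

The element $c$ lies in a finite-dimensional dg subcoalgebra $C'\ni1$. Let $R$ be the dual of $C'$; its augmentation ideal is nilpotent. The inclusion $C'\to C$ is a closed grouplike element of $R\otimes C$, hence equals $e^m$ for a Maurer--Cartan element $m$. Take $\ell$ to be evaluation at $c$.
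\end{proof}

\subsection{An example in even dimensions}
The conclusions of \cite{CCR} raise the problem of finding, for even $n$, observables with trivalent interactions and an even number of $B$-fields on the loop. Here is one. Take $N=3$, let all sums run over the permutations $(i,j,k)$ of $(1,2,3)$, and put
\begin{gather*}
O_1=\sum(y_i|y_j|x^i|x^j),\qquad
O_2=\sum\Bigl(\int y_iy_jy_k\Bigr)(x^i|x^j|x^k),\\
O_3=\sum\Bigl(\int x^ix^jy_k\Bigr)(y_i|y_j|x^k).
\end{gather*}
The $x^i$ are odd and the $y_i$ are even. No $\theta$-term occurs, since adjacent vertices have different indices. In $\OO O_2$ and $\OO O_3$, the terms that merge two knot vertices cancel by antisymmetry. What remains is
\[
\OO O_1=U-V,\qquad \OO O_2=-3U,\qquad \OO O_3=-V,
\]
where
\begin{gather*}
U=\sum(y_iy_j|x^i|x^j),\\
V=\sum\bigl[(y_i|y_jx^i|x^j)+(y_i|y_j|x^ix^j)+(x^jy_i|y_j|x^i)\bigr].
\end{gather*}
So $O=O_1+\frac13O_2-O_3$ is an observable. The cocycle $W(O)$ is a combination of the tripod and of the diagram with two crossed chords, the latter with coefficient $\pm6$. It is thus a nonzero trivalent cocycle of order two. By \cite[Theorem 1.1]{CCL}, $\langle O\rangle$ is a nonzero class in $H^{2(n-3)}(\Imb(S^1,\R^n))$.

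\section{Closed manifolds}
Let $M$ be a closed simply connected Riemannian manifold of dimension $n\ge4$, with unit tangent bundle $SM$. Let $F\to SM$ be a bundle with compact simply connected fiber. For compact $X$ we define $\Imb_F(X,M)$ as before. Now the propagator is not closed, and the larger collapses need not vanish. We build both effects into the differential.

Let $H$ be the space of harmonic forms on $M$. We fix a \emph{propagator} \cite[\S2]{CW}, i.e., an $(n-1)$-form $\eta$ on the compactified configuration space of two points with these properties:
\begin{itemize}
\item $\eta_{vu}=(-1)^n\eta_{uv}$;
\item $\eta$ integrates to one on the fibers of the boundary $SM$;
\item $\dd\eta\in H\otimes H$ represents the diagonal class, up to sign.
\end{itemize}

\subsection{The complex}
Diagrams now have edges $\eta_{uv}$, $u\ne v$, possibly multiple. Bulk vertices have any valence and are decorated by $\Omega^*(M)$. Knot vertices are decorated by $\Omega^*(F)$. For the moment we allow vacuum components and bare moving vertices. The integral $I$ is defined as before.

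For each collapsing set $T$, let $B_T$ be the space of configurations in a tangent space of $M$ described in the proof of Theorem~\ref{thm-chain}. It is a bundle over $M$ if $T$ has at most one knot vertex, and over $SM$ otherwise. Let $a_T$ be the fiber integral of the edges inside $T$.

The differential $\de$ is the sum of three operations, with the signs of Stokes' formula:
\begin{enumerate}
\item apply $\dd$ to a decoration;
\item replace an edge by $\dd\eta$, which decorates its two ends;
\item replace a collapsing set $T$, with its inner edges, by one vertex decorated by $a_T$ times the decorations in $T$.
\end{enumerate}
Thus $\dd I=I\de$ by Stokes' theorem.

To see that $\de^2=0$, apply Stokes' theorem to $B_T$. Its faces of codimension one correspond to the collapsing sets $T'\subsetneq T$. So $\dd a_T$ is the signed sum of the terms in which an inner edge is replaced by $\dd\eta$ and of the products $a_{T/T'}a_{T'}$. These are exactly the terms of $\de^2$ in which both operations take place within $T$. All other terms cancel in pairs.

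The integrand is degenerate along $B_T$, so that $a_T=0$, in the following cases:
\begin{itemize}
\item[(i)] the graph spanned by $T$ is disconnected and has a component made of bulk vertices;
\item[(ii)] $|T|\ge3$ and some vertex has no edge in $T$;
\item[(iii)] $|T|\ge3$, $T$ has at most one knot vertex, and some vertex has exactly one edge in $T$.
\end{itemize}

By (i), $\de$ obeys the Leibniz rule with respect to vacuum components. So we may replace each vacuum component by its integral, which is a number. By (i) and (ii), a bare knot vertex collapses only with a single adjacent knot vertex. For a bare moving vertex the two such terms cancel. So the diagrams with a bare moving vertex span a subcomplex, on which $I$ vanishes, and we divide by it. We call the resulting complex $\cD_M(X)$.

\subsection{Completeness}
\begin{Thm}\label{thm-M}
For every closed simply connected manifold $M$ of dimension at least four, the map $I\colon\cD_M(X)\to\Omega^*(\Imb_F(X,M))$ is a quasi-isomorphism.
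\end{Thm}
\begin{proof}
Lemma~\ref{lem-cube} holds in $M$ with the same proof. To repeat the proof of Theorem~\ref{thm-qi}, we need Lemma~\ref{lem-mark}, Lemma~\ref{lem-int}, and the estimate for the source of \eqref{tot}.

\emph{Marked points.} Choose a complement of the constants in $\Omega^*(F)$, so that each vertex is either bare or nonbare. Since a bare vertex collapses only with a single neighbor, $\sigma$ is still a chain map. For the same reason, $\de$ does not increase the number of nonbare knot vertices. Filter by this number. The cone arguments of Lemma~\ref{lem-mark} apply unchanged to the associated graded complexes. The filtration is exhaustive and bounded below, so the lemma holds.

\emph{Intervals.} Let $\Conf^F_S$ be the space of $S$-tuples in $F$ with distinct images in $M$. If $X$ is a union of intervals, then $\Imb_F(X,M)\simeq\Conf_S^F$. So we must show that
\begin{equation}\label{local}
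I\colon\cA(S)\to\Omega^*(\Conf^F_S)
\end{equation}
is a quasi-isomorphism.

Let $\cG(S)$ be defined like $\cA(S)$, but with the points of $S$ decorated by $\Omega^*(M)$. We first show by induction on $|S|$ that $\cG(S)\to\Omega^*(\Conf_S(M))$ is a quasi-isomorphism. We have $\cG(\emptyset)=\R$. For $z\in S$, consider the subcomplex
\[
\mathcal K=\cG(S\setminus z)\otimes\Bigl(H\oplus\bigoplus_{v\in S\setminus z}\R\,\eta_{zv}\Bigr),
\]
where $H$ decorates $z$. The fibers of $\Conf_S(M)\to\Conf_{S\setminus z}(M)$ are punctured copies of $M$. On each of them the second factor restricts to a complex that computes the cohomology of the fiber. By the induction hypothesis and the Leray--Hirsch argument, $I$ is a quasi-isomorphism on $\mathcal K$.

It remains to see that $H^*(\mathcal K)\to H^*(\cG(S))$ is onto. Let $k\Gamma$ be obtained from $\Gamma$ by turning $z$ into a bulk vertex $w$ and attaching a new undecorated $z$ by an edge $\eta_{zw}$. The terms of $\de k\Gamma$ are of four kinds.
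\begin{itemize}
\item The collapse of $\{z,w\}$ gives $\pm\Gamma$, with a sign independent of $\Gamma$. All other collapses containing $z$ vanish by (i)--(iii).
\item Replacing the new edge by $\dd\eta$ gives an element of $\mathcal K$.
\item A collapse containing $w$ and a point of $S\setminus z$ gives an element of $\mathcal K$.
\item The remaining terms cancel against $k\de\Gamma$.
\end{itemize}
So the identity is homotopic to a chain map with values in $\mathcal K$, as required.

Now $\cA(S)=\cG(S)\otimes_{A}\Omega^*(F)^{\otimes S}$, where $A=\Omega^*(M)^{\otimes S}$. The $A$-module $\cG(S)$ is semifree, as one sees by filtering by the number of edges plus bulk vertices. The space $\Conf_S^F$ is the pullback of the bundle $F^S\to M^S$ to $\Conf_S(M)$, and $M^S$ is simply connected. So \eqref{local} is a quasi-isomorphism by the Eilenberg--Moore theorem \cite[\S7]{FHT}.

\emph{The estimate.} The source of \eqref{tot} is again quasi-isomorphic to the quotient spanned by the diagrams with a moving vertex on every $J_i$. Filter it by the number $p\ge r$ of moving vertices. Each graded piece is a direct sum of complexes
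\[
\cA(X_0\sqcup S)\Big/\sum_{v\in S}\cA(X_0\sqcup S\setminus v),\qquad |S|=p,
\]
shifted down by $p$. By \eqref{local}, such a quotient is quasi-isomorphic to $\Tot$ of the cube $T\mapsto\Omega^*(\Conf^F_{X_0\sqcup S\setminus T})$.

Forgetting one point is a fibration with simply connected fiber, hence $2$-connected. By (GK) with $q=0$, the faces of dimension $t\ge2$ are $((t-1)(n-2)+1)$-cartesian, and this number is at least $2t-1\ge\lceil3t/2\rceil$. So Lemma~\ref{lem-cube}(a) applies with $c=3/2$. After the shift, there is no cohomology in degrees below $p/2\ge r/2$. This replaces \eqref{deg} and completes the proof.
\end{proof}

\section{Conclusions}
In $\R^n$, $n\ge4$, the loop observables of $BF$ theory produce the whole real cohomology of the spaces of knots and links. Whether an expectation value vanishes in cohomology is a finite combinatorial question about its Feynman diagrams.

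This requires more general observables than those of \cite{CCR}. The dimension of $\frg$ grows with the degree of the class, and the couplings range over a nilpotent dg algebra. We do not claim that a fixed Lie algebra suffices, nor that the interactions may be taken gauge invariant.

On a closed simply connected manifold we have shown that the Feynman integrals are complete. We have not lifted the cocycles to BV observables there, because the map $s$ is not compatible with replacing vacuum components by numbers. Manifolds that are not simply connected, such as the compact ones with an acyclic flat connection considered in \cite{CCR}, are not treated here.

\end{document}
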